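\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde O}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{The Whole Spectrum with Relative Error\\ in Matrix Multiplication Time:\\ Algorithms and Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

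\begin{document}
\maketitle

\begin{abstract}
Algorithms for spectrum approximation are measured against the $n^\omega$ cost of a full SVD. In finite precision, that cost was only known to buy \emph{additive} error. A matrix with small integer entries can have singular values as small as $2^{-\Theta(n\log n)}$. To find all of them to relative error, or just to test positive semidefiniteness, earlier methods take at least $n^{2.5}$ bit operations, even if $\omega=2$.

We remove the dependence on the condition number. Given a symmetric integer matrix with $b$-bit entries, we compute every eigenvalue to relative error $\epsilon$, together with eigenvectors, in $n^\omega\poly(b,\log(n/\epsilon))$ bit operations. The same bound follows for all singular values of a general matrix, for all multiplicatively smooth spectral sums, and for the inertia, the polar factor and the leverage scores. The exponent for the spectrum is optimal unless triangles can be detected faster than matrices can be multiplied. As a further application, we compute the exact inverse of any nonsingular matrix with small integer entries in $n^{3+o(1)}$ bit operations, which nearly matches the size of the output.

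We also show that hardness does not require high accuracy. Approximating all singular values within \emph{any constant factor} is as hard as triangle detection for integer matrices with $\tO(n^2)$ bits in total. For floating point matrices it is as hard as finding a maximum weight triangle.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $A$ be an $n\times n$ matrix with singular values $\sigma_1\ge\dots\ge\sigma_n$. Many quantities of interest are \emph{spectral sums}
\[
\mathcal S_f(A)=\sum_{i=1}^n f(\sigma_i).
\]
Musco, Netrapalli, Sidford, Ubaru and Woodruff \cite{MNSUW} asked how the cost of learning the spectrum compares with the cost $n^\omega$ of matrix multiplication. They beat $n^\omega$ for sums in which the small singular values can be ignored, such as the nuclear norm. They also showed that inverse polynomial accuracy suffices to detect triangles in a graph.

That comparison takes $n^\omega$ as the price of the whole spectrum. This is right when arithmetic is exact and has unit cost. It was not known in the model where the hardness of triangle detection is conjectured, in which we count operations on bits or short words. There, $\tO(n^\omega)$ time gives each $\sigma_i$ up to $\pm\sigma_1/\poly(n)$, and so gives no relative information about smaller singular values. These can be as small as $2^{-\Theta(n\log n)}$ even for nonsingular $\pm1$ matrices \cite{AV97}. Sums such as $\sum_i\sigma_i^{-p}$ are dominated by them, and one tiny eigenvalue can decide whether a matrix is positive semidefinite (PSD). Running a numerical algorithm with enough digits to see these values costs a further factor of $n$.

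We study the cost of the whole spectrum when each value is wanted to relative error, with no assumption on conditioning.

\subsection{Our Contributions}

Throughout, $\omega$ is any constant larger than the exponent of matrix multiplication. By \cite{OpenAI}, any $\omega>9/4$ may be used.

\paragraph{Upper Bounds:}
Our main result is that matrix multiplication time suffices.

\begin{theorem}[Relative Error Diagonalization]\label{thm:main}
Let $M\in\Z^{n\times n}$ be symmetric with $b$-bit entries, and let $\epsilon\in(0,1/2)$. Algorithm~\ref{alg} uses $n^\omega\poly(b,\log(n/\epsilon))$ bit operations. With high probability it outputs $r=\rank(M)$, a matrix $U\in\mathbb C^{n\times r}$, and a real diagonal $r\times r$ matrix $\Lambda$ in floating point, such that
\[
M=\hat U\Lambda\hat U^*\quad\text{for some $\hat U$ with}\quad \norm{\hat U-U}\le\epsilon\quad\text{and}\quad\norm{\hat U^*\hat U-I}\le\epsilon .
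\]
In particular, after sorting both lists, each nonzero eigenvalue of $M$ is within a factor $1\pm\epsilon$ of the corresponding entry of $\Lambda$.
\end{theorem}

The factorization is exact, and all of the error lies in the well conditioned factor. This is the usual form of a high relative accuracy guarantee \cite{DGESVD}. Table~\ref{table} lists consequences. Among them, we approximate $\mathcal S_f(A)$ for every multiplicatively smooth $f$, without the small tail condition of \cite{MNSUW}.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Problem} & \textbf{Earlier bound} & \textbf{New bound} & \textbf{Result}\\\hline
All singular values, relative error & at least $n^{\eta}$ & $n^\omega$ & Cor.~\ref{cor:sv}\\\hline
Inertia, PSD testing & $n^{\eta}$ & $n^\omega$ & Cor.~\ref{cor:sign}\\\hline
Matrix sign, polar factor & $n^{\omega+1}$ & $n^\omega$ & Cor.~\ref{cor:sign}\\\hline
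Exact inverse & $n^{\omega+1}$ & $n^{3+o(1)}$ & Cor.~\ref{cor:inv}\\\hline
\end{tabular}
\caption{\small Worst case bit complexity for $O(\log n)$-bit entries and $\epsilon=1/\poly(n)$, ignoring logarithmic factors. Earlier bounds are the best known to us. Here $\eta$ is the exponent of the characteristic polynomial algorithm of \cite{KV}. It is below $2.70$, and is still $2.5$ if the exponent of matrix multiplication is $2$.}\label{table}
\end{table}

\paragraph{Lower Bounds:}
By \cite{MNSUW}, the eigenvalues of a graph Laplacian to relative error $\Theta(n^{-4})$ reveal whether the graph has a triangle. So the exponent in Theorem~\ref{thm:main} is optimal unless triangle detection is polynomially faster than matrix multiplication.

That reduction needs high accuracy. In Theorem~\ref{thm:lower} we give reductions that tolerate an arbitrary constant factor in every singular value. If $O(n)$ entries may have $\tO(n)$ bits, one such approximation detects triangles. If the entries are floating point numbers with $O(\log n)$-bit exponents, it finds the maximum weight of a triangle. That problem is subcubically equivalent to all pairs shortest paths \cite{VW10}, and we know of no algorithm for it with exponent near $\omega$. Thus the fixed point input format in Theorem~\ref{thm:main} matters. For entries of constant size we obtain weaker, but still superlinear, bounds.

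\paragraph{What Remains Open:}
We do not decide whether constant factor approximations to all singular values can be found faster than matrix multiplication when all entries are small. Our constant factor reductions say nothing about polynomially conditioned inputs. Our algorithm is Monte Carlo, its dependence on $b$ is polynomial rather than linear, and it does not cover eigenvalues of nonsymmetric matrices.

\subsection{Related Work on Computing the Spectrum}

The algorithms of \cite{MNSUW} were improved in \cite{DMY,DS}, and the nuclear norm of a dense matrix can now be approximated in $\tO(n^2\poly(1/\epsilon))$ time. The lower bounds were sharpened in \cite{DKS}, again for inverse polynomial $\epsilon$. These algorithms do not resolve very small singular values.

Diagonalization with backward error $\delta\norm{M}$ takes $n^\omega\polylog(n/\delta)$ bit operations \cite{DDH,BGKS,Shah,Sob}. To deduce relative error one must take $\delta$ below the inverse of the condition number. Jacobi type methods attain relative accuracy in $O(n^3)$ operations for special classes, such as diagonal scalings of well conditioned matrices \cite{DV,DGESVD}.

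In exact linear algebra, Storjohann \cite{Sto05} computes the determinant and solves one linear system in $\tO(n^\omega)$ bit operations, and the Smith form has the same cost \cite{BLS}. The known exact route to the spectrum or the inertia goes through the characteristic polynomial \cite{KV}. The exact inverse was known to take $n^{3+o(1)}$ bit operations for well conditioned matrices \cite{Sto15}.

We use several ideas from this literature. Trading dimension against precision is central to Smith form algorithms \cite{EGV,BLS}, where invariant factors play the role of our singular values. Lemma~\ref{lem:lift} is a real version of high order lifting \cite{Sto05}, with a numerical approximate inverse as in \cite{Wan}. Lemma~\ref{lem:lin} is a form of partial linearization \cite{GSSV}. Clarkson \cite{Cla} improves conditioning by exact column operations and charges their cost to the determinant. The new step is to combine these ideas so that every system to which lifting is applied is well conditioned, and then to read the spectrum from the resulting basis.

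\subsection{Algorithmic Approach}

\paragraph{A Budget for Small Singular Values:}
The nonzero singular values of an integer matrix have product at least $1$. So at most $k=\tO(n/L)$ of them are below $2^{-L}$. To study these we need $k$ vectors with $O(L)$ bits per entry. That is $\tO(n^2)$ bits, for every $L$. We aim to spend $\tO(n^\omega)$ time on each of $O(\log n)$ values of $L$.

\paragraph{Long Solutions from Short Residues:}
Suppose first that $K$ is a well conditioned integer matrix, and that we want $L$ bits of $K^{-1}B$, where $B$ has $k$ columns. Iterative refinement takes $L$ sequential rounds, each too thin to benefit fully from fast multiplication. However, the bits near position $s$ depend only on $2^sB$ modulo the lattice generated by $K$. This residue has a short representative, and repeated squaring finds all $L$ residues with $O(\log L)$ full size products.

\paragraph{From Well Conditioned to Arbitrary Matrices:}
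We mix the columns of the input randomly and run block Gram--Schmidt. Block sizes halve while the precision doubles. The finished columns are nearly orthonormal and span \emph{exactly} the right subspace. The obstacle is that their entries are long, whereas lifting needs short entries. We therefore replace each long column by its binary digits, linked by equations $2x_{t+1}=x_t$. The budget keeps the new dimension at $\tO(n)$. Because the links contract, the new system is still well conditioned.

\paragraph{From a Graded Basis to Eigenvalues:}
We apply this construction to $M^2$. For a shift $\lambda$ of size $2^{-\Theta(L)}$, the last $k$ basis vectors then determine $\lambda(M-\lambda I)^{-1}$ on the range of $M$, up to a small error. This operator maps the eigenvalues between $\lambda$ and $2\lambda$ to values above $1$, where additive accuracy suffices. There are $O(L)$ shifts to try at this precision. They cost $\tO(k^\omega L)$ each, and $k^\omega L^2=\tO(n^\omega)$.

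\subsection{Lower Bound Approach}

If $H$ is the cube of an adjacency matrix, then $H_{ii}>0$ exactly when vertex $i$ lies in a triangle. It is easy to make $H$ appear inside the inverse of a triangular matrix. The difficulty is that the off-diagonal entries of $H$ swamp its diagonal. We give each vertex its own numerical scale. Off-diagonal entries then act as a small multiplicative perturbation, while $H_{ii}$ splits a pair of singular values at the $i$th scale. The scales act like the successive queries in lower bounds for dynamic algorithms \cite{AVW}. For weighted graphs we store weights in exponents, following \cite{Yuv}.

\subsection{Paper Outline}

\noindent\textbf{Section \ref{sec:prelim}: Preliminaries.} Notation and quoted facts.

\smallskip\noindent\textbf{Section \ref{sec:basis}: Graded Bases.} The orthogonalization primitive.

\smallskip\noindent\textbf{Section \ref{sec:spectrum}: Relative Error Diagonalization.} The proof of Theorem~\ref{thm:main} and its applications.

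\smallskip\noindent\textbf{Section \ref{sec:lower}: Lower Bounds.} Hardness of constant factor approximation.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Matrix Properties:} We write $\norm{\cdot}$ for the spectral norm and $X^+$ for the pseudoinverse. For $X$ with $k$ columns, $\sigma_{\min}(X)=\sigma_k(X)$. An \emph{isometry} is a matrix with orthonormal columns. If $\norm{X^*X-I}\le\delta<1$, then $X$ is within $\delta$ of an isometry with the same range.

\medskip\noindent\textbf{Fast Matrix Multiplication:} The exponent is the same over $\mathbb Q$ and $\mathbb C$ \cite{BCS}. So $k\times k$ matrices of $L$-bit integers can be multiplied exactly in $k^\omega L\polylog(kL)$ bit operations. \emph{Time} means bit operations.

\medskip\noindent\textbf{Asymptotic Notation:} Fix an integer $\beta=O(b+\log(n/\epsilon))$ such that $2^\beta$ bounds both $n/\epsilon$ and the norm of the input. The notation $\tO(\cdot)$ hides factors $\beta^{O(1)}$. High probability means probability $1-O(2^{-\beta})$. For a sufficiently large even constant $c$, set
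\[
g=2^{c\beta},\qquad L_j=20c\beta\cdot2^j\quad(j\ge0),\qquad\text{so that }2^{L_0}=g^{20}.
\]
A run that exceeds its time bound is stopped and counted as a failure.

\medskip\noindent\textbf{Lengths:} A matrix has \emph{length} $L\ge1$ if its entries are multiples of $2^{-L}$ of magnitude at most $2^L$. It is \emph{compact} if it has $\tO(n)$ rows and the lengths of its columns sum to $\tO(n)$.

\medskip\noindent\textbf{Other:} Besides Weyl's inequalities, we use the following results.

\begin{fact}[Ostrowski, see \cite{HJ}]\label{fact:ost}
Let $\Lambda$ be real, diagonal and nonsingular, and let $\norm{X^*X-I}\le\epsilon<1$. In sorted order, the nonzero eigenvalues of $X\Lambda X^*$ are the entries of $\Lambda$ times factors in $[1-\epsilon,1+\epsilon]$.
\end{fact}

\begin{fact}[Davis--Kahan \cite{DK}]\label{fact:dk}
Let $R,R'$ be Hermitian. Let $Z$ be an isometry whose columns are eigenvectors of $R'$ with eigenvalues at least $1$. Let $P$ project onto the eigenvectors of $R$ with eigenvalues at most $1-\gamma$. Then $\norm{PZ}\le\norm{R-R'}/\gamma$.
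\end{fact}

\begin{fact}[Additive Error Diagonalization \cite{BGKS,Shah}]\label{fact:diag}
Given a Hermitian $k\times k$ matrix $F$ and $\delta\in(0,1/2)$, a randomized algorithm running in time $k^\omega\polylog(k/\delta)$ returns, with constant probability, a matrix $S$ and a real diagonal $\Theta$ with $\norm{S^*S-I}\le\delta$ and $\norm{F-S\Theta S^*}\le\delta\norm F$.
\end{fact}

The output of Fact~\ref{fact:diag} can be checked in Frobenius norm, after dividing $\delta$ by $k$. With $O(\beta)$ repetitions per call, all of our calls succeed with high probability.

\section{Graded Bases via Lifting}\label{sec:basis}

In Section~\ref{sec:arith} we collect operations on matrices with long columns. In Section~\ref{sec:solve} we solve well conditioned problems to high precision. Section~\ref{sec:gs} uses them to orthogonalize an arbitrary integer matrix.

\subsection{Arithmetic with Long Columns}\label{sec:arith}

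\begin{lemma}[Products]\label{lem:prod}
Let $kL=\tO(n)$. Let $Y,Y'$ have $\tO(n)$ rows, at most $k$ columns and length $O(L)$. The following can be computed exactly in time $\tO(n^\omega)$.
\begin{enumerate}
\item $CY$, for a compact $C$ of length $O(L)$.
\item $Y^TY'$, and $YW$ for $W$ of length $O(L)$ with at most $k$ columns.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand each column of $C$ in binary, with signs attached to the digits. This gives $C=C'\Delta$. Here $C'$ has entries in $\{0,\pm1\}$ and $\tO(n)$ columns, and each row of $\Delta$ has one nonzero entry $2^t$ with $|t|=O(L)$. The matrix $\Delta Y$ has $\tO(n)$ rows, at most $k$ columns and length $O(L)$. Expand it in the same way as $Y''\Delta'$, where $Y''$ has $O(kL)$ columns. Compute $C'Y''$ by fast multiplication. Each of the $\tO(nk)$ entries of $(C'Y'')\Delta'$ is a sum of $O(L)$ shifted $O(\beta)$-bit integers, which takes $\tO(L)$ time with one carry propagation.

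For the second part, cut into $k\times k$ blocks. The cost is $\tO((n/k)k^\omega L)=\tO(n^2k^{\omega-2})$.
\end{proof}

The next lemma is a standard consequence of recursive block elimination, as in \cite{DDH}. We prove it in Appendix~\ref{app}, since we rely on its nearly linear dependence on $L$.

\begin{lemma}[Whitening]\label{lem:white}
Let $G$ be symmetric and $k\times k$, with $2^{-L}I\preceq G\preceq2^LI$ and $L\ge\log_2(2k)$. In time $k^\omega L\polylog(kL)$ we can compute $W$ of length $O(L)$ with $\norm{W^TGW-I}\le2^{-L}$.
\end{lemma}

\begin{lemma}[Linearization]\label{lem:lin}
Let $C$ be compact, with entries of magnitude less than $2$. In time $\tO(n^2)$ we can write $C=C'N^{-1}E$, where $C',N,E$ have dimensions $\tO(n)$ and entries in $\{0,\pm\frac12,\pm1\}$, and $\norm{N^{-1}}\le2$, $\norm E=1$.
\end{lemma}
\begin{proof}
A column of length $\ell$ equals $\sum_{t=0}^\ell2^{-t}c_t$, where the $c_t$ have entries in $\{0,\pm1\}$. Make $c_0,\dots,c_\ell$ columns of $C'$. Give $N$ a diagonal block $I-\frac12\Sigma$ of size $\ell+1$, where $\Sigma$ is the lower shift matrix. Let the corresponding column of $E$ be the first unit vector $e$ of this block. Then $(I-\frac12\Sigma)^{-1}e=(1,\frac12,\dots,2^{-\ell})^T$, and $\norm{(I-\frac12\Sigma)^{-1}}\le2$.
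\end{proof}

\subsection{Well Conditioned Systems}\label{sec:solve}

\begin{lemma}[Real High Order Lifting]\label{lem:lift}
Let $K$ be a nonsingular integer matrix of dimension $D=\tO(n)$ with $\norm K,\norm{K^{-1}}\le2^{O(\beta)}$. Let $B\in\Z^{D\times k}$ have $O(\beta)$-bit entries, and let $kL=\tO(n)$. We can compute $K^{-1}B$ with entrywise error $2^{-L}$ in time $\tO(n^\omega)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:white} to $K^TK$ with error $\delta=2^{-\Theta(\beta)}$, and put $\tilde K=WW^TK^T$. Since $KW$ is square, $\norm{K\tilde K-I}\le\delta$. Hence $\norm{\tilde K-K^{-1}}\le\delta\norm{K^{-1}}$. Choose $\delta$ so that $\tilde KZ$ is entrywise within $1/8$ of $K^{-1}Z$ whenever the entries of $Z$ are at most $2D^3\norm K^2(1+\norm B)$ in magnitude. This will cover every use of $\tilde K$.

For integer matrices, write $Z\equiv Z'$ if $K^{-1}(Z-Z')$ is integral. Define
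\[
\red(Z)=Z-K\lfloor\tilde KZ\rceil,
\]
where $\lfloor\cdot\rceil$ rounds to the nearest integer. Then $\red(Z)\equiv Z$. The entries of $K^{-1}\red(Z)$ have magnitude at most $1$, so those of $\red(Z)$ have magnitude at most $D\norm K$. Observe that $P\equiv2^tI$ implies $PZ\equiv2^tZ$ for every integer $Z$.

Set $P_1=2I$ and $B_0=B$. For $t=1,2,4,\dots$ up to $L$, compute
\[
[B_t,\dots,B_{2t-1}]=\red\bigl(P_t\,[B_0,\dots,B_{t-1}]\bigr),\qquad P_{2t}=\red(P_t^2).
\]
By induction $P_t\equiv2^tI$ and $B_s\equiv2^sB$. There are $O(\log L)$ products, with dimensions $\tO(n)$ and $O(\beta)$-bit entries. One more such product gives all the matrices $\tilde KB_s$.

Fix an entry $x$ of $K^{-1}B$, and let $y_s$ be the same entry of $\tilde KB_s$. Then $y_s=2^sx+m_s+e_s$ with $m_s\in\Z$, $m_0=0$ and $|e_s|\le1/8$. The number $d_s=e_s-2e_{s-1}$ has magnitude at most $3/8$ and equals $y_s-2y_{s-1}$ modulo $1$. So we can compute it. Telescoping gives
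\[
y_0+\sum_{s=1}^L2^{-s}d_s=x+2^{-L}e_L .
\]
Forming these sums takes $\tO(DkL)=\tO(n^2)$ time.
\end{proof}

\begin{lemma}[Regression with Long Columns]\label{lem:ls}
Let $Q$ be compact with $\norm{Q^TQ-I}\le1/4$. Let $B$ be an integer matrix with $k$ columns and $O(\beta)$-bit entries. Let $L\ge\beta$ and $kL=\tO(n)$. In time $\tO(n^\omega)$ we can compute $\tilde Y$ of length $O(L)$ with $\norm{\tilde Y-Q^+B}\le2^{-L}$.
\end{lemma}
\begin{proof}
Write $Q=Q'N^{-1}E$ by Lemma~\ref{lem:lin}. Consider the square system in $(\rho,y,s,s')$:
\[
\rho+Q's=b_1,\qquad E^Ts'=b_2,\qquad Ns-Ey=b_3,\qquad N^Ts'-Q'^T\rho=b_4 .
\]
Substituting $s=N^{-1}(Ey+b_3)$ and $s'=N^{-T}(Q'^T\rho+b_4)$ leaves
\[
\begin{pmatrix}I&Q\\Q^T&0\end{pmatrix}\begin{pmatrix}\rho\\y\end{pmatrix}
=\begin{pmatrix}b_1-Q'N^{-1}b_3\\b_2-E^TN^{-T}b_4\end{pmatrix}.
\]
The singular values of $Q$ lie in $[1/2,2]$, so this last matrix has inverse of norm $O(1)$. Thus the full system is nonsingular, with inverse of norm $O((1+\norm{Q'})^2)\le2^{O(\beta)}$. After multiplication by $2$, its coefficients are integers of magnitude at most $2$. When $b_2=b_3=b_4=0$, its solution has $y=Q^+b_1$. Apply Lemma~\ref{lem:lift} with precision $L+O(\beta)$, taking the columns of $B$ as $b_1$.
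\end{proof}

\subsection{Orthogonalization}\label{sec:gs}

Given a rank $r\ge1$, let $J=\lfloor\log_2r\rfloor$. Split $r$ columns into consecutive blocks $0,\dots,J$. Block $j\ge1$ has $2^{J-j}$ columns, and block $0$ has the remaining $r-2^J+1$. We write $X_j$ for block $j$ of $X$, and $X_{<j}$, $X_{\le j}$, $X_{\ge j}$ for unions of blocks. Let $k_j$ be the number of columns in blocks $j,\dots,J$. Then
\begin{equation}\label{eq:budget}
k_j<2^{J-j+1},\qquad\text{and so}\qquad k_jL_j=O(\beta n).
\end{equation}

\begin{theorem}[Graded Basis]\label{thm:basis}
Let $A\in\Z^{n\times n}$ be nonzero with $\norm A\le2^{2\beta}$. In time $\tO(n^\omega)$, with high probability, we can compute $r=\rank(A)$, a matrix $\Omega\in\Z^{n\times r}$ with $\norm\Omega\le g$, and an invertible block upper triangular $T$, together with $X=A\Omega$ and $Q=XT$, such that for every $j$:
\begin{enumerate}
\item $\sigma_{r-2^{J-j}+1}(A)\ge2^{-L_j}$ and $\sigma_{\min}(X_{\le j})\ge2^{-L_j}$.
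\item $Q_j$ and $T_j$ have length $O(L_j)$. In particular, $Q$ and $T$ are compact.
\item $\norm{Q_j^TQ_j-I}\le2^{-30L_j}$ and $\norm{Q_{<j}^TQ_j}\le2^{-30L_j}$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Rank.} A nonzero $r\times r$ minor of $A$ has at most $2\beta n$ prime factors. With high probability, the rank modulo a random prime with $\Theta(\beta)$ bits therefore equals $r$. It can be computed in time $\tO(n^\omega)$ \cite{IMH}.

\emph{Property 1.} The product $\prod_{i\le r}\sigma_i(A)^2$ is, up to sign, a nonzero coefficient of the characteristic polynomial of $A^TA$. So it is at least $1$. For $1\le k\le r$ this gives $1\le2^{2\beta r}\sigma_{r-k+1}(A)^k$. For $k=2^{J-j}$ we have $r/k<2^{j+1}$, and the first bound follows.

Draw the entries of $\Omega$ independently and uniformly from $\{1,\dots,\sqrt g\}$. For $i\le r$, let $V^{(i)}$ hold the top $i$ right singular vectors of $A$, let $\Omega^{(i)}$ hold the first $i$ columns of $\Omega$, and let $S=V^{(i)T}\Omega^{(i)}$. Then $\sigma_{\min}(A\Omega^{(i)})\ge\sigma_i(A)\sigma_{\min}(S)$. It suffices to show that $\sigma_{\min}(S)\ge1$ for all $i$.

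The distance from column $l$ of $S$ to the span of the other columns is at least $|w^Tz|$. Here $z$ is column $l$ of $\Omega$, and $w\in\R^n$ is a unit vector independent of $z$. Some coordinate of $w$ has magnitude at least $n^{-1/2}$. Conditioning on the other coordinates of $z$ gives
\[
\Pr\bigl[|w^Tz|\le\sqrt n\bigr]\le(2n+1)/\sqrt g .
\]
By a union bound over $i$ and $l$, all these distances exceed $\sqrt n$ with high probability. Their reciprocals are the row norms of $S^{-1}$, so $\norm{S^{-1}}\le1$.

\emph{Construction.} For $j=0,\dots,J$, do the following. Property 3 for the earlier blocks gives $\norm{Q_{<j}^TQ_{<j}-I}\le1/4$. By Lemma~\ref{lem:ls}, compute $Y$ with $\norm{Y-Q_{<j}^+X_j}\le2^{-32L_j}$. Form $R=X_j-Q_{<j}Y$ exactly. For $j=0$, terms involving earlier blocks are absent.

The columns of $Q_{<j}$ are exact combinations of those of $X_{<j}$. So for every $v$ there is a $u$ with $Rv=X_{<j}u+X_jv$. Property 1 then gives $\sigma_{\min}(R)\ge2^{-L_j}$. Also $\norm R\le\norm{X_j}+1\le2^{L_j}$. By Lemma~\ref{lem:white}, compute $W$ with $\norm{W^TR^TRW-I}\le2^{-30L_j}$. Set, exactly,
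\[
Q_j=RW,\qquad T_j=(I_j-T_{<j}Y)W,
\]
where $I_j$ is block $j$ of the $r\times r$ identity. Then $Q_j=XT_j$, and $W$ is invertible.

\emph{Property 3.} The first bound holds by the choice of $W$. It implies $\norm W\le2\cdot2^{L_j}$. Since $Q_{<j}^TR=Q_{<j}^TQ_{<j}(Q_{<j}^+X_j-Y)$, we get
\[
\norm{Q_{<j}^TQ_j}\le2\cdot2^{-32L_j}\cdot2\cdot2^{L_j}\le2^{-30L_j}.
\]

\emph{Property 2 and runtime.} The matrices $Y$ and $W$ have length $O(L_j)$, with constants that do not depend on the lengths of earlier blocks. So step $j$ increases the maximum length by an additive $O(L_j)$. Since $\sum_{i\le j}L_i<2L_j$, Property 2 follows. By \eqref{eq:budget} and Lemmas~\ref{lem:prod}, \ref{lem:white} and~\ref{lem:ls}, each of the $J+1$ steps takes $\tO(n^\omega)$ time.
\end{proof}

\section{Relative Error Diagonalization via Spectral Windows}\label{sec:spectrum}

We now prove Theorem~\ref{thm:main}, assuming $M\ne0$. Section~\ref{sec:window} reduces each window of the spectrum to a small matrix. Section~\ref{sec:assemble} combines the windows, and Section~\ref{sec:apps} gives applications.

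\subsection{Compressing a Window}\label{sec:window}

Choose $\xi$ uniformly from $\{1+i/g:0\le i<g\}$. Call the numbers $\pm\xi2^t$, $t\in\Z$, \emph{shifts}. As in \cite{MNSUW}, the random offset keeps eigenvalues away from window boundaries. With high probability,
\begin{equation}\label{eq:sep}
|\mu-\lambda|\ge|\lambda|/g\qquad\text{for every eigenvalue $\mu$ of $M$ and every shift $\lambda$.}
\end{equation}
Indeed, each nonzero $\mu$ rules out only $O(1)$ of the $g$ choices of $\xi$. Assume from now on that \eqref{eq:sep} holds, and that Theorem~\ref{thm:basis} succeeds on $A=M^2$.

The \emph{window} of $\lambda$ is $\{\mu:1<\mu/\lambda<2\}$. Every nonzero eigenvalue lies in exactly one window. By Property 1 it satisfies $2^{-L_J}\le|\mu|\le2^\beta$, so we only need shifts with $2^{-6L_J}\le|\lambda|\le2^\beta$. The \emph{level} of such a shift is the least $j$ with $|\lambda|\ge2^{-6L_j}$. There are $O(L_j)$ shifts of level $j$, and if $j\ge1$ they satisfy $|\lambda|<2^{-3L_j}$.

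\begin{algorithm}[h]
\caption{Relative Error Diagonalization}\label{alg}
\textbf{Input:} Symmetric $M\in\Z^{n\times n}$ and $\epsilon\in(0,1/2)$.\quad
\textbf{Output:} $U$ and $\Lambda$.
\begin{algorithmic}
\State Apply Theorem~\ref{thm:basis} to $M^2$ to obtain $r$ and $Q$. Draw $\xi$.
\For{$j=0,\dots,J$}
\State Let $\hat V$ be $Q_{\ge j}$, rounded to multiples of $2^{-30L_j}$.
\State Compute $M\hat V$, and $G_p=\hat V^TM^p\hat V$ for $p=0,1,2$.
\For{each shift $\lambda$ of level $j$}
\State Find $W$ with $\norm{W^T(G_2-2\lambda G_1+\lambda^2G_0)W-I}\le2^{-L_j}$. \Comment{Lemma~\ref{lem:white}}
\State Set $F=\lambda W^T(G_1-\lambda G_0)W$.
\State Diagonalize $F$ with $\delta=g^{-20}$, obtaining $S$ and $\Theta$. \Comment{Fact~\ref{fact:diag}}
\For{each diagonal entry $\theta>1$ of $\Theta$, with column $s$ of $S$}
\State Append $\lambda(1+1/\theta)$ to $\Lambda$, and $(M-\lambda I)\hat VWs$ to $U$.
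\EndFor
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

Let $\mathcal H=\range(M)$. Let $R_\lambda$ act as $\lambda(M-\lambda I)^{-1}$ on $\mathcal H$, and as zero on $\mathcal H^\perp$. By \eqref{eq:sep}, $\norm{R_\lambda}\le g$. The matrix $F$ is a harmonic Rayleigh--Ritz compression of $R_\lambda$ \cite{PPV}. The next lemma shows that it loses almost nothing.

\begin{lemma}[Window Compression]\label{lem:window}
For a shift $\lambda$ of level $j$, let $\hat Z=(M-\lambda I)\hat VW$. Then
\[
\norm{\hat Z^T\hat Z-I}\le g^{-20},\qquad\norm F\le2g,\qquad\norm{R_\lambda-\hat ZF\hat Z^T}=O(g^{-19}).
\]
\end{lemma}
\begin{proof}
Write $L=L_j$ and $R=R_\lambda$. The first claim is the defining property of $W$.

\emph{The exact subspace.} Let $\mathcal V$ be the orthogonal complement of $\range(X_{<j})$ in $\mathcal H$. Let $P$ project onto $\mathcal Z=(M-\lambda I)\mathcal V\subseteq\mathcal H$. We claim that
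\begin{equation}\label{eq:comp}
\norm{R-PRP}\le2\cdot2^{-L}.
\end{equation}
If $j=0$, then $\mathcal Z=\mathcal H$ and the left side is zero. Let $j\ge1$. A vector $y\in\mathcal H$ is orthogonal to $\mathcal Z$ exactly when $(M-\lambda I)y\in\range(X_{<j})$. In that case
\[
y=(M-\lambda I)^{-1}M^2\Omega_{<j}v\qquad\text{for some }v.
\]
Since $\norm{M-\lambda I}\le g$, Property 1 gives $\norm y\ge2^{-L}\norm v/g$. By \eqref{eq:sep}, $\norm{M(M-\lambda I)^{-1}}\le1+g$. Hence
\[
\norm{Ry}=|\lambda|\,\norm{M^2(M-\lambda I)^{-2}\Omega_{<j}v}\le4g^3|\lambda|\,\norm v\le4g^42^L|\lambda|\,\norm y\le2^{-L}\norm y,
\]
where the last step uses $|\lambda|<2^{-3L}$. As $R$ vanishes on $\mathcal H^\perp$, this shows $\norm{R(I-P)}\le2^{-L}$. Symmetry of $R$ gives \eqref{eq:comp}.

\emph{Rounding errors.} The columns of $Q_{\ge j}$ lie in $\mathcal H$, and there are $k_j=\dim\mathcal V$ of them. Summing Property 3 over blocks shows that $Q_{\ge j}^TQ_{\ge j}-I$ and $Q_{<j}^TQ_{\ge j}$ have norm $O(2^{-30L})$. Also, $Q_{<j}$ is a well conditioned basis of $\range(X_{<j})$. So projecting $Q_{\ge j}$ onto $\mathcal V$, and passing to the nearest isometry, moves it by $O(2^{-30L})$. Thus there is an isometry $V$ with range $\mathcal V$ and $\norm{\hat V-V}\le2^{-25L}$.

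By \eqref{eq:sep}, $\sigma_{\min}((M-\lambda I)\hat V)\ge|\lambda|/(2g)\ge2^{-7L}$. So Lemma~\ref{lem:white} applies with parameter $O(L)$, and $\norm W\le2^{8L}$. Let $Z=(M-\lambda I)VW$, which has range $\mathcal Z$. Then
\[
\norm{\hat Z-Z}\le g2^{-17L},\qquad\text{and so}\qquad\norm{ZZ^T-P}=\norm{Z^TZ-I}\le2\cdot2^{-L}.
\]
Moreover $Z^TRZ=\lambda W^TV^T(M-\lambda I)VW$, and $F$ is the same expression with $\hat V$ in place of $V$. Therefore
\[
\norm{F-Z^TRZ}\le|\lambda|\cdot2^{16L}\cdot3g2^{-25L}\le2^{-8L}.
\]
This gives $\norm F\le2g$. It also shows that $\hat ZF\hat Z^T$ is within $O(g2^{-L})$ of $ZZ^TRZZ^T$, and hence of $PRP$. Combining this with \eqref{eq:comp} and $2^L\ge g^{20}$ finishes the proof.
\end{proof}

\subsection{Combining the Windows}\label{sec:assemble}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{One window.} Fix $\lambda$. By Lemma~\ref{lem:window} and Fact~\ref{fact:diag}, $\norm\Theta=O(g)$, and $\hat ZS$ is within $O(g^{-20})$ of an isometry $Z'$ with
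\begin{equation}\label{eq:close}
\norm{R_\lambda-Z'\Theta Z'^*}=O(g^{-19}).
\end{equation}
A nonzero eigenvalue $\mu$ of $M$ gives the eigenvalue $1/(\mu/\lambda-1)$ of $R_\lambda$. Since $2\lambda$ is also a shift, $|\mu/\lambda-2|\ge2/g$. So this eigenvalue is at least $1+1/g$ if $\mu$ is in the window, and at most $1-1/g$ otherwise. By Weyl's inequalities, the number of entries $\theta>1$ is exactly the number of eigenvalues in the window, counted with multiplicity.

Let $\Theta_\lambda$ hold these entries. Let $Z'_\lambda$, $U_\lambda$ and $\Lambda_\lambda$ be the corresponding parts of $Z'$, $U$ and $\Lambda$. Let $\mathcal H_\lambda$ be the exact invariant subspace of $M$ for the window. By Fact~\ref{fact:dk}, projecting $Z'_\lambda$ onto $\mathcal H_\lambda$ moves it by $O(g^{-18})$. The dimensions agree, so there is an isometry $E_\lambda$ with range $\mathcal H_\lambda$ within $O(g^{-18})$ of both $Z'_\lambda$ and $U_\lambda$. By \eqref{eq:close},
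\[
\norm{E_\lambda^*R_\lambda E_\lambda-\Theta_\lambda}=O(g^{-17}).
\]
Both matrices are $\succeq I$, so the same bound holds for their inverses. By invariance of $\mathcal H_\lambda$,
\[
B:=E_\lambda^*ME_\lambda/\lambda=I+(E_\lambda^*R_\lambda E_\lambda)^{-1}.
\]
Hence $B$ is within $O(g^{-17})$ of $\tilde B:=\Lambda_\lambda/\lambda=I+\Theta_\lambda^{-1}$. This remains true if $\Lambda_\lambda$ is rounded to $L_0$ significant bits. Both $B$ and $\tilde B$ have spectrum in $[1/2,3]$. So $Y_\lambda=B^{1/2}\tilde B^{-1/2}$ satisfies
\[
\norm{Y_\lambda-I}=O(g^{-17}),\qquad E_\lambda^*ME_\lambda=Y_\lambda\Lambda_\lambda Y_\lambda^* .
\]

\emph{All windows.} The spaces $\mathcal H_\lambda$ are mutually orthogonal and sum to $\mathcal H$. At most $n$ of them are nonzero. Let $\hat U$ be the concatenation of the matrices $E_\lambda Y_\lambda$. Then $M=\hat U\Lambda\hat U^*$ exactly, and
\[
\norm{\hat U^*\hat U-I}=O(g^{-17}),\qquad\norm{\hat U-U}=O(\sqrt n\,g^{-17}).
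\]
Both are at most $\epsilon$, even after $U$ is rounded to length $L_0$. Fact~\ref{fact:ost} gives the claim on eigenvalues.

\emph{Runtime.} Forming $M^2$ and its graded basis takes $\tO(n^\omega)$ time. At level $j$, so does forming $M\hat V,G_0,G_1,G_2$, by Lemma~\ref{lem:prod}. Each of the $O(L_j)$ shifts then involves only $k_j\times k_j$ matrices of length $O(L_j)$. By \eqref{eq:budget}, the total over these shifts is
\[
\tO(k_j^\omega L_j^2)=\tO(n^2k_j^{\omega-2})\le\tO(n^\omega).
\]
It remains to form the columns of $U$. Level $j$ produces at most $k_j$ of them. For $j=0$ this is clear. For $j\ge1$, Property 1 shows that $r-k_j$ eigenvalues have $\mu^2\ge2^{-L_{j-1}}$, which is too large for any window of level $j$. Collect the vectors $Ws$ of this level in a matrix $C$, and the vectors $\lambda Ws$ in a matrix $C'$. The new columns are $(M\hat V)C-\hat VC'$, and Lemma~\ref{lem:prod} computes them in time $\tO(n^\omega)$. There are $O(\log n)$ levels.
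\end{proof}

\subsection{Application to Spectral Sums, Inertia, and Inversion}\label{sec:apps}

All inputs here have $b$-bit integer entries, and all guarantees hold with high probability. Following \cite{MNSUW}, a positive function $f$ is \emph{$\delta_f$-multiplicatively smooth}, for $\delta_f\ge1$, if $|f'(x)|\le\delta_ff(x)/x$ for all $x>0$.

\begin{corollary}[Singular Values and Spectral Sums]\label{cor:sv}
For $A\in\Z^{n\times d}$ with $d\le n$, all singular values can be computed to relative error $\epsilon$ in time
\[
\tO(nd^{\omega-1})\qquad\text{or}\qquad\tO\bigl(\nnz(A)/\epsilon+d^\omega/\epsilon^2\bigr).
\]
For $\delta_f$-multiplicatively smooth $f$, we obtain $\mathcal S_f(A)$ to relative error $\epsilon$ from one such call, with error $\Theta(\epsilon/\delta_f)$, and $d$ evaluations of $f$.
\end{corollary}
\begin{proof}
Form $A^TA$ exactly and apply Theorem~\ref{thm:main}. For the second bound, first apply a sparse subspace embedding with $\tO(d/\epsilon^2)$ rows and $\tO(1/\epsilon)$ nonzeros per column \cite{NN}. It preserves every singular value to relative error $O(\epsilon)$, and its entries are $0,\pm1$ up to a common factor. The last claim holds because $\log f$ is $\delta_f$-Lipschitz in $\log x$, and zero singular values are identified exactly.
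\end{proof}

\begin{corollary}[Inertia, Sign and Leverage Scores]\label{cor:sign}
For $n\times n$ inputs, in time $\tO(n^\omega)$ we can compute:
\begin{enumerate}
\item the exact numbers of positive, negative and zero eigenvalues of a symmetric $M$;
\item $\sgn(M)$, and the polar factor of a general $A$, to error $\epsilon$ in norm;
\item all leverage scores of $A$, to relative error $\epsilon$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first part is read from the signs of $\Lambda$. In the proof of Theorem~\ref{thm:main} we have $\sgn(M)=\sum_\lambda\sgn(\lambda)E_\lambda E_\lambda^*$, and this is within $O(\sqrt n\,g^{-17})$ of $U\sgn(\Lambda)U^*$. The polar factor, taken to vanish on $\ker A$, is an off-diagonal block of the sign of $\bigl(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\bigr)$. Finally, Theorem~\ref{thm:basis} gives a basis $Q$ of $\range(A)$ with $\norm{Q^TQ-I}\le\epsilon$. Its squared row norms approximate the leverage scores.
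\end{proof}

For the last application we use the theorem of Storjohann \cite{Sto15}: a nonsingular $D\times D$ integer matrix $K$ with condition number $\kappa$ can be inverted exactly, by a Las Vegas algorithm, in $(D^3(\log\norm K+\log(D\kappa)))^{1+o(1)}$ bit operations.

\begin{corollary}[Exact Inverse]\label{cor:inv}
The exact inverse of any nonsingular $A\in\Z^{n\times n}$ can be computed in $n^{3+o(1)}\poly(b)$ bit operations.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:basis} gives $A^{-1}=\Omega TQ^{-1}$. Block $j$ of $\Omega T$ has length $\ell_j=O(L_j)$ and can be computed by Lemma~\ref{lem:prod}. Let $C_j$ agree with $2^{-\ell_j}\Omega T$ on block $j$ and vanish elsewhere. Then
\[
A^{-1}=\sum_{j=0}^J2^{\ell_j}C_jQ^{-1}.
\]
The matrix $C_jQ^{-1}$ is the lower left block of the inverse of $H_j=\bigl(\begin{smallmatrix}Q&0\\-C_j&I\end{smallmatrix}\bigr)$. The matrix $H_j$ is compact, its entries have magnitude less than $2$, and $\norm{H_j^{-1}}=O(n)$. Write $H_j=H'N^{-1}E$ by Lemma~\ref{lem:lin}, and let $K=\bigl(\begin{smallmatrix}0&H'\\-E&N\end{smallmatrix}\bigr)$. The Schur complement of $N$ in $K$ is $H_j$. So $H_j^{-1}$ is the upper left block of $K^{-1}$, and the block inverse formula gives $\norm{K^{-1}}\le\poly(n\beta)$.

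Thus $2K$ is an integer matrix of dimension $\tO(n)$, with entries of magnitude at most $2$ and polynomial condition number. Invert it by \cite{Sto15}, for each $j$. The resulting fractions have $\tO(n)$ bits, so adding and reducing them takes $\tO(n^3)$ time.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

An \emph{$\alpha$-approximate spectrum} of $A$ is a list $\tilde\sigma_i$ with $\sigma_i/\alpha\le\tilde\sigma_i\le\alpha\sigma_i$ for all $i$. Section~\ref{sec:paths} shows how such a list reveals path weights in a graph. Section~\ref{sec:hard} derives the hardness results.

\subsection{Reductions From Path Counting}\label{sec:paths}

Let $\Gamma$ be a directed acyclic graph with edge weights at least $1$, and with distinct sources $u_1,\dots,u_k$ and sinks $v_1,\dots,v_k$. Call these $2k$ vertices \emph{ports}. The weight of a path is the product of its edge weights. Let $H_{ij}$ be the total weight of the paths from $u_i$ to $v_j$. Let $h\ge1$ bound the total path weight between any two vertices.

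For each $i$, fix a weighted path with edge weights at least $1$. Attach a copy of it leading into each of $u_i$ and $v_i$, and a reversed copy leading out of each, all on new vertices. Let $d_i$ be the Euclidean norm of the vector of path weights from the new vertices of an incoming copy to its port. Let $W$ be the $N\times N$ weighted adjacency matrix of the resulting graph, and set $A=I-W$.

\begin{lemma}[One Scale per Port]\label{lem:scales}
Let $\rho\ge100Nh^2$. Suppose that $d_{i+1}\ge\rho d_i$ for all $i<k$, and that $d_1^2\ge\rho d_k$. Define $s_i\ge1$ by $s_i-1/s_i=H_{ii}$. Then $\sigma_{2(k-i)+1}(A^{-1})$ is within a factor $1.1$ of $d_i^2s_i$.
\end{lemma}
\begin{proof}
The entries of $A^{-1}=\sum_tW^t$ are total path weights. Consider the block of $A^{-1}$ from the new incoming vertices to the new outgoing vertices. Entries outside this block are at most $hd_k$. So setting them to zero changes the singular values by at most $Nhd_k$.

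The attached paths are disjoint. Hence, up to isometries on both sides, the block equals $D(I+B)D$, with rows and columns indexed by ports. Here $D$ is diagonal with $d_i$ at $u_i$ and at $v_i$. The matrix $B$ has $H_{ij}$ in position $(u_i,v_j)$ and is zero elsewhere. Split $B=B_<+B_=+B_>$ according to whether $i<j$, $i=j$ or $i>j$. Any product of two of these parts is zero. Therefore
\[
D(I+B)D=(I+DB_<D^{-1})\cdot D(I+B_=)D\cdot(I+D^{-1}B_>D).
\]
The entries of $DB_<D^{-1}$ and $D^{-1}B_>D$ are at most $h/\rho$. So the outer factors are within $0.01$ of the identity. The middle factor is the direct sum of the matrices $d_i^2\bigl(\begin{smallmatrix}1&H_{ii}\\0&1\end{smallmatrix}\bigr)$, whose singular values are $d_i^2s_i$ and $d_i^2/s_i$.

Since $s_i\le2h$, these pairs occur in order of $i$. The least value is at least $d_1^2/(2h)\ge50Nhd_k$. The additive and multiplicative errors together are thus less than a factor $1.1$.
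\end{proof}

\subsection{Hardness of Constant Factor Approximation}\label{sec:hard}

\begin{theorem}[Approximate Spectra Detect Triangles]\label{thm:lower}
Fix $\alpha\ge1$.
\begin{enumerate}
\item Triangle detection on $n$ vertices reduces in $\tO(n^2)$ time to one $\alpha$-approximate spectrum of an integer matrix of dimension $O(n)$. In this matrix $O(n)$ entries have $O(n\log n)$ bits, and the others have $O(1)$ bits.
\item Finding the maximum weight of a triangle, for edge weights in $\{1,\dots,\poly(n)\}$, reduces in $\tO(n^2)$ time to one $\alpha$-approximate spectrum of a matrix of dimension $O(n)$. Its entries are $0$ or $\pm2^e$, with $O(\log n)$-bit exponents $e$.
\item Consider integer matrices with entries of magnitude $O(\alpha^2)$. If $\alpha$-approximate spectra in dimension $N$ take $O(N^\gamma)$ time, $\gamma\ge2$, then triangle detection takes $\tO(n^{\gamma+1/2})$ time. If they take $O(\nnz(A)^\gamma)$ time, $\gamma\ge1$, then for every fixed $q$, directed $q$-cycles in graphs with $m$ edges can be detected in randomized time $\tO(m^{\gamma+1/2})$.
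\end{enumerate}
\end{theorem}

By part 3, a dense algorithm with $\gamma<2.5$ yields subcubic triangle detection, and hence subcubic Boolean matrix multiplication \cite{VW10}. The directed cycle hypothesis says that for every $\delta>0$, some fixed cycle length cannot be detected in $O(m^{2-\delta})$ time \cite{AHRVW}. Under it, constant factor spectrum approximation needs $\nnz(A)^{3/2-o(1)}$ time.

\begin{proof}
Let $\Gamma$ have four layers, each a copy of the vertex set, with a copy of the edge set between consecutive layers. The ports $u_i$ and $v_i$ are the first and last copies of vertex $i$. Paths from $u_i$ to $v_i$ correspond to oriented triangles through $i$. Since the $d_i$ are known, Lemma~\ref{lem:scales} lets us recover every $s_i$ within a factor $1.1\alpha$.

\emph{Part 1.} Give every edge of $\Gamma$ weight $t=\lceil2\alpha^2\rceil$. Then $s_i=1$ if $i$ is in no triangle, and $s_i\ge t>(1.1\alpha)^2$ otherwise. So the two cases can be told apart. Take $k=n$, and let $\rho=\poly(n)$ be a large enough power of two. Let the $i$th attached path be a single edge of weight $d_i=\rho^{k+i}$. The conditions of Lemma~\ref{lem:scales} hold, and $N=8n$.

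\emph{Part 2.} Let $t=\poly(n)$ be a power of two exceeding $4\alpha^2n^2$. Give an edge of weight $w$ the weight $t^w$ in $\Gamma$. Let $w_i$ be the maximum weight of a triangle through $i$, or $0$ if there is none. Then $t^{w_i}\le s_i\le2n^2t^{w_i}$, so our estimate of $s_i$ determines $w_i$. Choose the $d_i$ as before, with $\rho$ the least power of two above $100Nh^2$. Since $\log h\le\poly(n)$, all exponents have $O(\log n)$ bits.

\emph{Part 3.} Use the weights of part 1, but treat only $k$ vertices at a time as ports. Let $\rho=2^\ell$, and let the $i$th attached path have $(k+i)\ell$ edges of weight $2$. Then
\[
d_i^2=\tfrac43\bigl(4^{(k+i)\ell}-1\bigr),\qquad d_{i+1}\ge2^\ell d_i,\qquad d_1^2\ge2^{2\ell-1}d_k .
\]
We add $O(k^2\ell)$ vertices and edges, and $\ell=O(\log n)$ suffices for Lemma~\ref{lem:scales}. With $k=\lceil\sqrt n\rceil$, all vertices are covered by $O(\sqrt n)$ calls in dimension $\tO(n)$.

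For $q$-cycles, discard isolated vertices and color the rest at random with $q$ colors \cite{AYZ}. Let the layers of $\Gamma$ be the color classes, followed by a second copy of the first class. Keep only edges from one layer to the next. A path between the two copies of a vertex is a $q$-cycle, and a fixed $q$-cycle survives with probability at least $q^{-q}$. Here $h=\poly(m)$. With $k=\lceil\sqrt m\rceil$, each of $O(\log m)$ colorings needs $O(\sqrt m)$ calls on matrices with $\tO(m)$ nonzeros.
\end{proof}

\small
\normalsize

\appendix
\section{Additional Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:white}]
We give a recursive procedure. Its input is $G$ with $\mu^{-1}I\preceq G\preceq\mu I$, and $\delta\le1/2$. Its output is $W$ with $\norm{W^TGW-I}\le\delta$.

Any such $W$ has $\norm W^2\le2\mu$. So changing $G$ or $W$ by $\delta/(100\mu^2)$ in norm changes $W^TGW$ by at most $\delta/10$. We may therefore round the input and the output to length $O(\log(k\mu/\delta))$, provided we achieve error $\delta/2$ in between. The rounded input has spectrum in $[1/\nu,\nu]$, where $\nu=2\mu$.

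If $k=1$, approximate $G^{-1/2}$ directly. Otherwise split $G$ into $2\times2$ blocks of nearly equal size, and put $\delta'=\delta/(6\nu^2)$. Recursively compute $W_1$ for $G_{11}$ with error $\delta'$. Let
\[
H=\begin{pmatrix}-W_1W_1^TG_{12}\\I\end{pmatrix},\qquad
G'=H^TGH=G_{22}-G_{21}W_1\bigl(2I-W_1^TG_{11}W_1\bigr)W_1^TG_{12}.
\]
The first expression gives $G'\succeq\nu^{-1}I$, and the second gives $G'\preceq\nu I$. Recursively compute $W_2$ for $G'$ with error $\delta'$, and return
\[
W=\left[\begin{pmatrix}W_1\\0\end{pmatrix},\ HW_2\right].
\]
The diagonal blocks of $W^TGW$ are within $\delta'$ of the identity. The upper right block is $(I-W_1^TG_{11}W_1)W_1^TG_{12}W_2$, which has norm at most $2\nu^2\delta'$. So the total error is at most $3\nu^2\delta'=\delta/2$.

Start with $\mu=2^L$ and $\delta=2^{-L}$. The recursion has depth $O(\log k)$. Throughout, $\log\mu=O(L)$ and $\log(1/\delta)=O(L\log(2k))$. Each call makes $O(1)$ matrix products and two calls of half the size. The total time is thus $k^\omega L\polylog(kL)$. The final rounding leaves length $O(L)$.
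\end{proof}

\end{document}
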